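# EICHLER MATRICES IN MANY VARIABLES AND A UNIFORM DENSITY THEOREM

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The Hecke eigenvalues attached to a genus of positive definite quadratic forms are shown to follow the Plancherel law with a power saving, uniformly in the number of variables (above an absolute bound), the genus and the weight. As a consequence, the Sarnak–Xue density hypothesis holds for these families up to one absolute constant in the exponent. The eigenvalues of Eichler's matrices become Gaussian as the number of variables grows, and theta-series of low degree detect a vanishing part of them.

**Key words**: automorphs, density hypothesis, Hecke operators, Plancherel measure, quadratic forms, theta-series.

*Contents*

Introduction
§1. Hecke operators on a genus
§2. Mean numbers of representations
§3. Automorphs of small rank
§4. Automorphs of large rank
§5. Characters of automorphs
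§6. Traces of Hecke operators
§7. Distribution of eigenvalues
§8. Concluding remarks
References

## Introduction

M. Eichler [8] described the action of Hecke operators on theta-series by matrices which count automorphs of quadratic forms. For ternary forms, F. Andrianov [1] lifted automorphs to the even Clifford algebra and so gave an arithmetical explanation of Shimura's correspondence [20]. He closed by asking what happens in more than three variables, where this construction is not available. We take up the spectral side of that question and determine how the eigenvalues of Eichler's matrices are distributed in many variables.

Consider a genus of positive definite forms in $n$ variables and a weight $\rho$. Let $N$ be the dimension of the corresponding space of modular forms on the orthogonal group; for trivial $\rho$ it is the class number $h$. At a good prime $p$ an eigenform $f$ has Satake parameters $x_i^{\pm1}$. We write $p^{\sigma_p(f)}$ for their largest absolute value, so that $\sigma_p(f)=0$ is the Ramanujan property. Our main results are Theorems 1.1–1.3, and they imply the following (see §1 for definitions).

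PROPOSITION. *There are absolute constants $\kappa>0$ and $n_0$ with the following properties for all $n\ge n_0$, all genera and all weights.*

*i) The mean over the eigenforms of a polynomial $F$ in the Satake parameters, of height at most $N^{\kappa/n}$, differs from its Plancherel integral by at most $N^{-\kappa/n}\|F\|$.*

*ii) Let $p$ be good, $\sigma\ge\sigma_0>0$ and $N\ge N_0(p,\sigma_0)$. Then at most $N^{1-\kappa\sigma/n}$ eigenforms have $\sigma_p(f)\ge\sigma$.*

*iii) For a fixed good $p$ and $n\to\infty$, the eigenvalues of the $p$-neighbour operator, divided by the square root of its degree, tend in distribution to the standard normal law.*

COROLLARY. *Let $n\ge n_0$, let $p$ be an odd good prime, $h\ge h_0(p)$ and $g<n/2-1$. Then the $h$ theta-series of degree $g$ of the genus span a space of dimension at most $h^{1-\kappa(n/2-1-g)/n}$.*

The density hypothesis of P. Sarnak and X. Xue [17] predicts the exponent $1-2\sigma/(n-2)+\varepsilon$ in ii). We obtain it only up to the value of $\kappa$, and our $\kappa$ is very small. The order $1/n$ is best possible, both in ii) and in the range of heights in i) (see §8).

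For $GL_2$ the Plancherel law goes back to Sarnak [16] and J.-P. Serre [19]. S. W. Shin and N. Templier [21] proved it with a power saving for a fixed reductive group and growing level or weight. J. Matz and Templier [13] derived density estimates from a result of this kind on $GL_n$. In these works the exponents depend on the group. The sharp density exponent is known in some families of bounded rank, for example [9] and [10]. G. Chenevier [4] treated a fixed genus with $p\to\infty$. We know of no estimate in the literature with exponents that are uniform in the rank and the level. Arthur's classification, which underlies [6] and [9], is not used here.

The difficulty is that nontrivial automorphs abound in our range. An even unimodular lattice has a reflection of index at most $n$, while i) involves indices up to $n^{cn}$. We show that automorphs which are $\pm1$ on a large subspace are just few enough for square-root cancellation (§3). Every other automorph forces two blocks of a small Gram matrix to coincide, and by Siegel's theorem this is very unlikely (§4). Mass estimates of this general kind were used for groups of units by J. Biermann [3] and E. Bannai [2], and for short vectors by W. van Woerden [25].

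## Notations

$V$ is a positive definite rational quadratic space of dimension $n$, with scalar product $(x,y)$. $L$ is a lattice in $V$ and $L^*$ is its dual. The genus $\mathcal G$ is the orbit of $L$ under the finite adelic orthogonal group, and $L_1,\dots,L_h$ represent its classes. The *mean* of a function on the classes is taken with weights proportional to $|O(L_i)|^{-1}$. Equivalently, it is the integral against the invariant probability measure on $O(V)\backslash O(V\otimes\mathbb A_f)$.

The *exponents* $e_1,\dots,e_n$ of $L$ at a prime $\ell$ are the valuations of the elementary divisors of its Gram matrix. A *weight* is an irreducible representation $\rho$ of $O(V\otimes\mathbb R)$ with $\rho(-1)=1$. We put
$$\mathfrak d=\prod_\ell \ell^{\,\min_j\sum_i|e_i-j|},\qquad \mathfrak w=(\dim\rho)^{1/n},\qquad Q=n^n\,\mathfrak d\,\mathfrak w .$$

An element $\gamma\in O(V)$ is called an *automorph*; an integral multiple $a\gamma$ is an automorph with multiplier $a^2$ in the sense of [1]. Its *index* and *rank* are
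$$D(\gamma)=[L:L\cap\gamma^{-1}L],\qquad r(\gamma)=\min_\pm\operatorname{rank}(1\mp\gamma).$$
For $\gamma\neq\pm1$ fix a sign giving the minimum. Let $W_\gamma$ be the image of $1\mp\gamma$, and $\eta(\gamma)$ the determinant of $1\mp\gamma$ on $W_\gamma$. Both $1$ and $\gamma$ map $L\cap\gamma^{-1}L$ into $L$, so $D(\gamma)\det(x-\gamma)\in\mathbb Z[x]$. Hence
$$D(\gamma)\eta(\gamma)\in\mathbb Z,\qquad 0<\eta(\gamma)\le 2^{r(\gamma)}. \tag{0.1}$$

The letter $C$ denotes absolute constants, and $n$ is always larger than an absolute constant $n_0$.

## 1. Hecke operators on a genus

Suppose that $\mathbf q(x)=(x,x)/2$ is integral on $L$. A prime $p$ is *good* if the quadric $\mathbf q=0$ is smooth modulo $p$; all primes not dividing $\det L$ are good. For such $p$ write $n=2k+\epsilon$, where $k$ is the Witt index at $p$ and $\epsilon\in\{0,1,2\}$.

A modular form of weight $\rho$ is a function $f$ on $\mathcal G$ with $f(\gamma\Lambda)=\rho(\gamma)f(\Lambda)$ for $\gamma\in O(V)$. Let $\Lambda,\Lambda'\in\mathcal G$ agree away from $p$. Their quotients by $\Lambda\cap\Lambda'$ are both isomorphic to $\bigoplus\mathbb Z/p^{\lambda_i}$ for some $\lambda_1\ge\dots\ge\lambda_k\ge0$. The operator $T_\lambda$ sums $f$ over all $\Lambda'$ in position $\lambda$. The number of these, its *degree*, satisfies
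$$d_\lambda\ge p^{\sum\lambda_i(n-2i)}. \tag{1.1}$$
For trivial $\rho$ the $T_\lambda$ are Eichler's matrices, and $T_p=T_{(1,0,\dots,0)}$ is the $p$-neighbour matrix. These operators are self-adjoint and commute. We fix a basis of $N$ common eigenforms.

We use the theorems of I. Satake [18] and I. G. Macdonald [12] in the following form. The local algebra spanned by the $T_\lambda$ is isomorphic, over $\mathbb R$, to the algebra of Laurent polynomials in $x_1,\dots,x_k$ invariant under permutations and inversions. Give $x^\lambda$ the degree $|\lambda|=\sum|\lambda_i|$. The $T_\lambda$ with $|\lambda|\le d$ span the polynomials of degree at most $d$. The operator $T_p$ corresponds to $p^{n/2-1}\tau_1$, where $\tau_j=\sum_i(x_i^j+x_i^{-j})$.

Put $t=1/p$. The Plancherel measure $\mu_p$ is the probability measure on the torus $|x_i|=1$ with density proportional to
$$\prod_{i<j}\left|\frac{(1-x_ix_j)(1-x_i/x_j)}{(1-tx_ix_j)(1-tx_i/x_j)}\right|^2\ \prod_i\left|\frac{1-x_i^2}{1-t^\epsilon x_i^2}\right|^2. \tag{1.2}$$
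If $F$ corresponds to $\sum c_\lambda T_\lambda$, then
$$\int F\,d\mu_p=c_0,\qquad \|F\|^2:=\int|F|^2d\mu_p=\sum|c_\lambda|^2d_\lambda . \tag{1.3}$$

All this extends by tensor products to finitely many good primes, with $\mu=\prod\mu_p$. The *height* of $F$ is the maximum of $\prod_p p^{|\lambda(p)|}$ over its monomials. We write $F(f)$ for the eigenvalue on $f$, which is the value of $F$ at the Satake parameters of $f$. It is real if $F$ has real coefficients. Put $c=10^{-18}$.

THEOREM 1.1. *One has $1\le N\le Q^{3n}$. If $F$ has height at most $Q^c$, then*
$$\Bigl|\frac1N\sum_fF(f)-\int F\,d\mu\Bigr|\le Q^{-1/10000}\,\|F\| .$$

THEOREM 1.2. *For every good prime $p$ and every $\sigma>0$,*
$$\#\{f:\sigma_p(f)\ge\sigma\}\le N(\log Q)^{60}\bigl(p^nQ^{-c/4}\bigr)^\sigma .$$

THEOREM 1.3. *Fix $m$. Consider any sequence of genera and weights with $n\to\infty$, and distinct good primes $p_1,\dots,p_m$ with $\log p_i=o(\log Q)$. Then the eigenvalues of the operators $T_{p_i}/\sqrt{\deg T_{p_i}}$ tend jointly in distribution to independent standard normal variables.*

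## 2. Mean numbers of representations

Call an integral symmetric matrix $T$ of order $s$ *reduced* if $1\le T_{11}\le\dots\le T_{ss}$ and $|T_{ij}|\le T_{ii}/2$ for $i<j$. In an integral lattice choose vectors one after another, each shortest outside the span of the previous ones. They realize the successive minima, and their Gram matrix is reduced.

LEMMA 2.1. *i) A lattice of rank $s$ has at most $D^s$ sublattices, at most $D^s$ overlattices, and at most $3^{s^2}D^{2s}$ automorphs of index $D$.*

*ii) At most $C^{s^2}X^{(s+1)/2}$ reduced matrices have $\prod T_{ii}\le X$.*

*iii) At most $(Cs)^{2s^2}X^{(s+1)/2}$ classes of positive integral lattices of rank $s$ have determinant at most $X$.*

*Proof.* i) There are fewer than $\ell^s$ sublattices of prime index $\ell$. Induction and duality give the first two bounds. An automorph maps $L\cap\gamma^{-1}L$ isometrically onto $L\cap\gamma L$, and both have index $D$. By Minkowski's lemma a finite subgroup of $GL_s(\mathbb Z)$ embeds in $GL_s(\mathbb F_3)$. So there are at most $3^{s^2}$ isometries between two given lattices.

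ii) Group the matrices by the conditions $2^{u_i}\le T_{ii}<2^{u_i+1}$, and put $u=\sum u_i\le\log_2X$. A group has at most $C^{s^2}2^{\sum(s-i+1)u_i}$ members, and
$$\sum_i(s-i+1)u_i=\frac{s+1}2u-\sum_{i<s}\frac{i(s-i)}2(u_{i+1}-u_i).$$
Sum the geometric series in $u$ and in the differences $u_{i+1}-u_i\ge0$.

iii) By Minkowski's second theorem the successive minimal vectors have $\prod T_{ii}\le s^sX$ and span a sublattice of index at most $s^{s/2}$. Apply ii) and i). ∎

Rescale the form so that $j=0$ attains the minimum in the definition of $\mathfrak d$ at every prime. Then $L\cap L^*$ has exponents $|e_i|$. It is therefore integral of determinant $\mathfrak d$. Its index in $L$ is at most $\mathfrak d$ and depends only on the genus. Lemma 2.1 gives $h\le(Cn)^{2n^2}\mathfrak d^{(3n+1)/2}$, whence
$$N\le h\dim\rho\le Q^{3n}. \tag{2.1}$$

Call a lattice *normalized* if it is integral and, at every prime, at least $n/4$ of its exponents vanish. The next lemma uses transformations of G. L. Watson's type [22].

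LEMMA 2.2. *After rescaling the form, there is a map from $\mathcal G$ onto a genus of normalized lattices of determinant $\Delta\ge\mathfrak d^{1/2}$. It commutes with the adelic orthogonal group and does not change the completions at good primes. In particular it preserves means.*

*Proof.* Nothing needs to be done at good primes. At another prime $\ell$ let $j$ be a median of the exponents. Passing to the local dual if necessary, assume that $\sum\max(e_i-j,0)\ge\frac12\sum|e_i-j|$.

A Jordan splitting shows that the operation $\Lambda\mapsto(\Lambda\cap\ell^v\Lambda^*)+\ell\Lambda$ adds $2$ to the exponents below $v$ and leaves the others unchanged. Repeat it with $v=j-1$ until all exponents $\le j$ have become $j-1$ or $j$. If $j-1$ now occurs at least $n/4$ times, divide the form by $\ell^{j-1}$. Otherwise $j$ occurs at least $n/4$ times; apply the operation once with $v=j$ and divide the form by $\ell^j$. In both cases each original exponent $e_i$ has become at least $\max(e_i-j,0)$. ∎

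From here to the end of §4 the lattice $L$ is normalized, of determinant $\Delta$. We put
$$P=n^n\Delta,\qquad\text{so that}\qquad Q\le(P\mathfrak w)^2 . \tag{2.2}$$

LEMMA 2.3. *Let $s\le n/20$, let $T$ be positive definite and integral of order $s$, and let $U\supset\mathbb Z^s$ be an overlattice of index $J$. The mean number of $X=(x_1,\dots,x_s)\in L^s$ with Gram matrix $T$ and $XU\subset L^*$ is at most*
$$C^{ns}\,n^{-ns/2+s^2/4}(\det T)^{(n-s-1)/2}\,\omega .$$
*One may take $\omega=\Delta^{-s/2}$ if $J=1$, and $\omega=J^{s+1-9n/16}\Delta^{-s/20}$ for any $J$.*

*Proof.* By Siegel's theorem with congruence conditions [23], the mean equals
$$\prod_{n-s<j\le n}\frac{\pi^{j/2}}{\Gamma(j/2)}\cdot(\det T)^{(n-s-1)/2}\Delta^{-s/2}\prod_\ell\alpha_\ell .$$
Here $\alpha_\ell$ is the density at $T$ of the image, under the Gram map, of the Haar probability measure of $L_\ell^s$ restricted to the set $XU\subset L_\ell^*$. By Stirling's formula the first product is at most $C^{ns}n^{-ns/2+s^2/4}$.

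Let $Y$ be a random $s$-tuple in the unimodular Jordan component of $L_\ell$, which has rank $a\ge n/4$. The characters of $\mathrm{Sym}_s(\mathbb Z_\ell)$ are $T\mapsto\psi(\operatorname{tr}(AT)/2)$, where $\psi$ is the standard character of $\mathbb Q_\ell/\mathbb Z_\ell$ and $A$ runs over symmetric matrices modulo even integral ones. Let $\nu(A)$ be the order of the image of $A:\mathbb Z_\ell^s\to(\mathbb Q_\ell/\mathbb Z_\ell)^s$.

Squaring the Gauss sum shows that the mean of this character at $\mathrm{Gram}(Y)$ has squared modulus at most the probability that $YA$ is integral. That probability is $\nu(A)^{-a}$. Modulo integral matrices, at most $\nu^{2s}$ matrices have $\nu(A)=\nu$: choose first the image and then the homomorphism. By Fourier inversion the density of $\mathrm{Gram}(Y)$ is everywhere at most
$$\beta_\ell=|2|_\ell^{-s}\sum_{v\ge0}\ell^{v(2s-n/8)},\qquad\text{and}\qquad\prod_\ell\beta_\ell\le2^{s+1}.$$

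After a change of basis in $\mathbb Z_\ell^s$, the condition $XU\subset L_\ell^*$ reads $x_m\in\ell^{j_m}L_\ell^*$ for $m=1,\dots,s$, where $\ell^{\sum j_m}=J_\ell$ is the $\ell$-part of $J$. It has probability
$$\pi_\ell=\prod_{m,i}\ell^{-\max(j_m-e_i,0)} .$$
Conditionally on it, the Jordan components of $X$ are independent, and the unimodular one is distributed as $Y\operatorname{diag}(\ell^{j_m})$. This scaling multiplies the density of the Gram matrix by at most $J_\ell^{s+1}$. Adding an independent summand does not increase the supremum of a density. Thus $\alpha_\ell\le\pi_\ell J_\ell^{s+1}\beta_\ell$, which settles the case $J=1$.

In general,
$$J^{n/2}\Delta^{-s/2}\prod_\ell\pi_\ell=\prod_\ell\prod_m\ell^{-\frac12\sum_i|j_m-e_i|}.$$
For $j\ge0$ the sum $\sum_i|j-e_i|$ is at least $jn/4$ and at least $\sum e_i-jn$. Hence it is at least $\frac15\sum e_i$, and so at least $jn/8+\frac1{10}\sum e_i$. The last product is therefore at most $J^{-n/16}\Delta^{-s/20}$. ∎

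## 3. Automorphs of small rank

The exponent $n/2$ in the next estimate has to be exact, since it will be cancelled against (1.1).

THEOREM 3.1. *Let $1\le r\le n/40$. The mean number of automorphs with $r(\gamma)=r$, $D(\gamma)=D$ and $\eta(\gamma)=\eta$ is at most*
$$(D\eta)^{n/2}\,D^{2r+1}\,2^{-nr}\,P^{-r/20}.$$

*Proof.* At the cost of a factor $2$, assume that $W=W_\gamma$ is the image of $1-\gamma$. Put $M=L\cap W$ and $J=[L^*\cap W:M]$, and let $\mathrm{pr}$ be the orthogonal projection onto $W$.

The map $1-\gamma$ sends $\mathrm{pr}(L\cap\gamma^{-1}L)$ into $M$. Comparing covolumes gives $[\mathrm{pr}\,L:M]\le D\eta$. The lattices $\mathrm{pr}\,L$ and $L^*\cap W$ are dual in $W$, so
$$\det M=[M^*:\mathrm{pr}\,L]\,[\mathrm{pr}\,L:M]\le JD\eta .$$

Fix one Gram matrix in each class of rank $r$, and choose a basis $X$ of $M$ with one of these matrices. Then $XU=L^*\cap W$ for one of at most $J^r$ overlattices $U$ of index $J$. By Lemmas 2.1 iii) and 2.3, the mean number of possible spaces $W$ is at most
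$$\sum_{J\ge1}J^r(Cr)^{2r^2}(JD\eta)^{n/2}\,C^{nr}n^{-nr/2+r^2/4}J^{r+1-9n/16}\Delta^{-r/20}.$$
The exponent of $J$ is $2r+1-n/16\le-2$. Since $9r/4\le 9n/160$, the sum is at most $(D\eta)^{n/2}n^{-nr/3}\Delta^{-r/20}$.

Given $W$, the automorph is determined by its restriction to $W$. This is an automorph of $M$ of index at most $D$, so there are at most $3^{r^2}D^{2r+1}$ choices. ∎

## 4. Automorphs of large rank

Put $\delta=10^{-6}$.

THEOREM 4.1. *The mean number of automorphs with $r(\gamma)>n/40$ and $D(\gamma)\le P^{\delta^2/20}$ is at most $P^{-\delta^2n/20}$.*

We use the notation
$$Z=P^{1/n}\ge n,\qquad s_0=\lfloor\delta n\rfloor,\qquad s=\lfloor n/120\rfloor,\qquad R=4Z^{1+400\delta}.$$
Let $m_i(\Lambda)$ be the squared successive minima of $\Lambda$. Call $L$ *regular* if $\prod_{i\le s_0}m_i(L)\ge Z^{(1-\delta)s_0}$. By Lemmas 2.1 ii) and 2.3, and Hadamard's inequality, the weighted proportion of irregular classes is at most
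$$C^{n^2}n^{-ns_0/2+s_0^2/4}Z^{(1-\delta)ns_0/2}\Delta^{-s_0/2}=C^{n^2}n^{s_0^2/4}Z^{-\delta ns_0/2}\le P^{-\delta^2n/5}. \tag{4.1}$$

LEMMA 4.2. *Suppose that a regular lattice $L$ has an automorph with $r(\gamma)>n/40$ and $D(\gamma)\le P^\delta$. Then $L$ represents a positive definite matrix*
$$T=\begin{pmatrix}A&B\\{}^tB&A\end{pmatrix} \tag{4.2}$$
*of order $2s$ with diagonal entries at most $R$.*

*Proof.* Put $L_0=L\cap\gamma^{-1}L$. Minkowski's theorem gives $\prod_{i\le n}m_i(L_0)\le Z^{n+2\delta n}$. Regularity gives $\prod_{i\le n-s}m_i(L_0)\ge Z^{(1-\delta)(n-s)}$. Hence
$$m_{n-s}(L_0)\le Z^{1+3\delta n/s}\le R/4 .$$
Let $v_1,\dots,v_{n-s}\in L_0$ realize the first minima, and let $V_1$ be their span.

Among the $v_i$ and $v_i+v_j$ we choose $x_1,\dots,x_s$ inductively, so that the $x_i$ and $\gamma x_i$ are independent. Let $V_0$ be the span of the vectors already chosen and their images. If no further choice is possible, the quadratic map $x\mapsto x\wedge\gamma x\in\bigwedge^2(V/V_0)$ vanishes at all $v_i$ and $v_i+v_j$. It then vanishes on $V_1$.

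Thus $\gamma x\equiv\theta(x)x\pmod{V_0}$ for $x\in V_1\setminus V_0$, with $\theta(x)\in\mathbb Q$. If $x$ and $y$ are independent modulo $V_0$, then $\theta(x)=\theta(x+y)=\theta(y)$. So $\theta$ is a constant, $(\gamma-\theta)V_1\subset V_0$, and $\operatorname{rank}(\gamma-\theta)<3s\le n/40$. The only possible rational eigenvalues of $\gamma$ are $\pm1$, so this contradicts $r(\gamma)>n/40$.

The Gram matrix of $x_1,\dots,x_s,\gamma x_1,\dots,\gamma x_s\in L$ has the required form. ∎

*Proof of Theorem 4.1.* We count the matrices (4.2) by placing a unit cube around each integral point.

The cube around $A+s1_s$ consists of positive matrices of trace at most $3sR$. So the number of $A$ is at most
$$e^{3s^2}\int_{S>0}e^{-(s/R)\operatorname{tr}S}dS=e^{3s^2}\Bigl(\frac Rs\Bigr)^{s(s+1)/2}\pi^{s(s-1)/4}\prod_{j=2}^{s+1}\Gamma\Bigl(\frac j2\Bigr)\le C^{n^2}R^{s(s+1)/2}n^{-s^2/4}.$$

Given $A$, put $A'=A+s1_s$. Since $T>0$, the cube around $B$ consists of matrices $A'^{1/2}KA'^{1/2}$ with $K$ of operator norm at most $2$. Such $K$ lie in a Euclidean ball of radius $2\sqrt s$ in $\mathbb R^{s^2}$. So the number of $B$ is at most
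$$(\det A')^s(C/\sqrt s)^{s^2}\le C^{n^2}R^{s^2}n^{-s^2/2}.$$

We have $\det T\le R^{2s}$. By Lemma 2.3 the weighted proportion of classes representing some matrix (4.2) is at most
$$C^{n^2}\,n^{-ns+s^2}\Delta^{-s}R^{s(n-2s-1)}\cdot R^{s(s+1)/2+s^2}n^{-3s^2/4}\le C^{n^2}Z^{400\delta ns-s^2/4}\le P^{-\delta n}.$$
Together with (4.1) and Lemma 4.2, this shows that the classes having an automorph as in the theorem have weight at most $P^{-\delta^2n/6}$. By Lemma 2.1 i), each of them has at most $3^{n^2}P^{(2n+1)\delta^2/20}$ such automorphs. Multiplying the two bounds proves the theorem. ∎

## 5. Characters of automorphs

For a saving in the weight we need the following bound.

LEMMA 5.1. *For $\gamma\ne\pm1$ with invariants $r$, $D$, $\eta$,*
$$\frac{|\operatorname{tr}\rho(\gamma)|}{\dim\rho}\le n^{4nr}D^{2r}\eta^{-n/2}\,\mathfrak w^{-r/14}.$$

*Proof. Step 1: reduction to a connected group.* If one of $\pm\gamma$ lies in $G=SO(n)$, call it $z$. The restriction of $\rho$ to $G$ has one or two irreducible constituents, of equal dimension. It suffices to bound $|\chi(z)|/\chi(1)$ for the character $\chi$ of each.

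Otherwise $n$ is even and $\det\gamma=-1$. By Weyl's formula for improper elements [24, Ch. VII], $\operatorname{tr}\rho(\gamma)$ is $0$ or $\pm\chi(z)$. Here $\chi$ is the character of $G=USp(n-2)$ with the same highest weight as $\rho$, and $z$ has the eigenvalues of $\gamma$ with one $1$ and one $-1$ removed.

In either case let $l=(l_i)$ be the highest weight plus the half-sum of the positive roots. In the symplectic case the dimension formulas give
$$\frac{\chi(1)}{\dim\rho}=\prod_i\frac{n/2-i}{l_i}\le1,\qquad \dim\rho\le\prod_{i<j}(l_i^2-l_j^2)\prod_il_i^2\le\Bigl(\prod_il_i\Bigr)^n. \tag{5.1}$$
So $\chi(1)/\dim\rho\le n^n/\mathfrak w$, which proves the lemma in this case when $r=1$. We may thus assume $r\ge2$ in the symplectic case.

*Step 2: the character formula.* Let $\Phi$ be the set of positive roots of $G$, and $\Phi_z$ the subset of those trivial on $z$. For a root system let $\varpi$ be the denominator in Weyl's dimension formula, written with coroots. It equals the product of the factorials of the exponents. Weyl's formula at a singular element (see [5, §1]) gives
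$$\frac{|\chi(z)|}{\chi(1)}\le\frac{\varpi(\Phi)}{\varpi(\Phi_z)}\ \prod_{\alpha\in\Phi\setminus\Phi_z}|1-\alpha(z)|^{-1}\ \sum_{w}\ \prod_{\alpha\in\Phi\setminus\Phi_z}|\langle wl,\alpha^\vee\rangle|^{-1}, \tag{5.2}$$
where $w$ runs over at most $n^n$ elements of the Weyl group.

The coordinates on which $z$ has its more frequent eigenvalue $\pm1$ give a factor of $\Phi_z$ of type $B$, $C$ or $D$ and of corank at most $r$. We have $\varpi(B_m)=\varpi(C_m)=\prod_{i\le m}(2i-1)!$ and $\varpi(B_{m-1})\le\varpi(D_m)\le\varpi(B_m)$. So the first factor in (5.2) is at most $(n!)^{r+1}\le n^{2nr}$.

Let $a,b$ run over the weights of the standard representation of $G$, and let $z_a$ be the corresponding eigenvalues of $z$. Consider ordered pairs $(a,b)$ with $b\ne\pm a$. Each positive root, apart from the long symplectic roots, equals $\pm(a-b)$ for exactly four pairs. Call a pair *separated* if $z_a\ne z_b$. There are at most $2nr$ separated pairs.

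*Step 3: the discriminant.* The eigenvalues $y_1,\dots,y_r$ of $\gamma$ on $W_\gamma$ are the roots of an integral polynomial with leading coefficient $D$. Hence $D\prod_{i\in I}y_i$ is an algebraic integer for every set $I$. The nonzero rational numbers $\prod_{y_i\ne y_j}(y_i-y_j)$ and $\prod_{y_i\ne\pm1}(1-y_i^2)$ therefore have absolute values at least $D^{-2r}$ and $D^{-2}$.

It follows that the product of the distances between unequal eigenvalues of $\gamma$, over all ordered pairs, is at least $\eta^{2(n-r)}D^{-2r}$. This product has at most $2nr$ factors, each at most $2$. Keep the factors belonging to separated pairs and take a fourth root. The long symplectic roots contribute at least $D^{-1}$. Using $\eta\le2^r$ we obtain
$$\prod_{\alpha\in\Phi\setminus\Phi_z}|1-\alpha(z)|\ge2^{-nr}\eta^{n/2}D^{-2r}. \tag{5.3}$$

*Step 4: the weight.* Fix $w$, and put $\partial(a,b)=\log(1+|\langle wl,a-b\rangle|)$. This function satisfies the triangle inequality. Let $S$ be its sum over all pairs, which does not depend on $w$, and $S'$ its sum over the separated pairs.

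If $(a,b)$ is not separated, there are at least $r/3$ weights $x$ for which both $(a,x)$ and $(x,b)$ are separated. Indeed, if $z_a=\pm1$ there are at least $r$ of them, or $r-1$ in the symplectic case. If $z_a$ is not real there are at least $n/2-3$. Averaging $\partial(a,b)\le\partial(a,x)+\partial(x,b)$ over these $x$ gives $S-S'\le(6n/r)S'$. Hence $S'\ge rS/(7n)$.

The dimension formula gives $\dim\rho\le2^ne^{S/2}$. In the symplectic case use (5.1) and $\prod l_i^2\le\prod_{i<j}(l_i+l_j)$. The numbers $\langle wl,\alpha^\vee\rangle$ are nonzero integers, so
$$\prod_{\alpha\in\Phi\setminus\Phi_z}|\langle wl,\alpha^\vee\rangle|\ge2^{-nr}e^{S'/4}\ge2^{-nr-r}\,\mathfrak w^{r/14}.$$
Inserting this and (5.3) in (5.2) proves the lemma. ∎

## 6. Traces of Hecke operators

LEMMA 6.1. *Over the normalized genus, the mean of*
$$\sum_{\gamma\ne\pm1,\ D(\gamma)\le Q^c}\frac{|\operatorname{tr}\rho(\gamma)|}{\dim\rho}\,\min\bigl(1,D(\gamma)^{r(\gamma)-n/2}\bigr)$$
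*is at most $Q^{-1/6000}$.*

*Proof.* Put $Y=Q^c$. By (2.2), $Y\le(P\mathfrak w)^{2c}$.

First let $r\le n/40$. The character ratio is at most $1$, so it is at most the power $1/200$ of the bound in Lemma 5.1. By (0.1), $\eta\le2^r$, and $\eta$ takes at most $2^rD$ values for a given $D$. By Theorem 3.1 the terms with given $r$ and $D$ contribute at most
$$D^{6r}P^{-r/20}n^{nr/50}\mathfrak w^{-r/2800}\le D^{6r}(P\mathfrak w)^{-r/2800}.$$
The sum over $D\le Y$ and $r\ge1$ is at most $(P\mathfrak w)^{-1/2900}$.

Now let $r>n/40$. If $\mathfrak w\le P^{10000}$, then $Y\le P^{\delta^2/20}$, and Theorem 4.1 bounds the contribution by $P^{-\delta^2n/20}$. If $\mathfrak w>P^{10000}$, then Lemma 2.1 i), Lemma 5.1 and $\eta\ge1/D$ bound it by
$$Y^{5n}P^{5n}\mathfrak w^{-n/560}\le\mathfrak w^{-n/1000}.$$
In both cases it is at most $(P\mathfrak w)^{-1}$. The total is at most $(P\mathfrak w)^{-1/3000}\le Q^{-1/6000}$. ∎

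*Proof of Theorem 1.1.* We return to the original genus. Let $F$ correspond to $T=\sum c_\lambda T_\lambda$, where $\lambda$ is a family indexed by good primes. Put $c(\Lambda,\Lambda')=c_\lambda$ if the two lattices are in position $\lambda$, and $c(\Lambda,\Lambda')=0$ if they differ at another prime. The space of modular forms is the direct sum of the spaces of $O(L_i)$-invariants in $\rho$. Therefore
$$\sum_fF(f)=\operatorname{tr}T=\sum_{i=1}^h\frac1{|O(L_i)|}\sum_{\gamma\in O(V)}c(L_i,\gamma L_i)\operatorname{tr}\rho(\gamma). \tag{6.1}$$

Suppose that $\gamma L_i$ is in position $\lambda$ and $c_\lambda\ne0$. Then $D(\gamma)=\prod p^{|\lambda(p)|}\le Q^c$. The group $(L_i+\gamma L_i)/L_i$ is a quotient of $(1\mp\gamma)L_i$, so each $\lambda(p)$ has at most $r(\gamma)$ nonzero parts. By (1.1) and (1.3),
$$|c_\lambda|\le\|F\|\,d_\lambda^{-1/2}\le\|F\|\min\bigl(1,D(\gamma)^{r(\gamma)-n/2}\bigr).$$
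This $\gamma$ preserves $L_i$ at all primes that are not good. So it has the same index for the normalized lattice of Lemma 2.2, and Lemma 6.1 applies.

Put $\mathfrak m=\dim\rho\cdot\sum|O(L_i)|^{-1}$ and $\xi=Q^{-1/6000}$. Separating $\gamma=\pm1$ in (6.1), for $F$ and for the constant $1$, gives
$$|\operatorname{tr}T-2\mathfrak mc_0|\le\mathfrak m\xi\|F\|,\qquad|N-2\mathfrak m|\le\mathfrak m\xi .$$
Hence $N>0$. Since $|c_0|\le\|F\|$, we get $|N^{-1}\operatorname{tr}T-c_0|\le2\xi\|F\|$. With (1.3) and (2.1) this proves the theorem. ∎

## 7. Distribution of eigenvalues

We need bounds for $\mu_p$ that are uniform in $k$ and $p$. Let $\nu$ be the distribution of the eigenvalues $x_i^{\pm1}$ of a Haar-random element of $SO(2k)$ if $\epsilon=0$, and of $USp(2k)$ otherwise. Comparing (1.2) with Weyl's integration formula and expanding the logarithms gives
$$d\mu_p=\frac{e^\Psi d\nu}{\int e^\Psi d\nu},\qquad\Psi=\sum_{j\ge1}\Bigl(\frac{t^j\tau_j^2}{2j}+\frac{b_j\tau_{2j}}j\Bigr), \tag{7.1}$$
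where $b_j=-t^j/2$ if $\epsilon=0$ and $b_j=t^{\epsilon j}-t^j/2$ otherwise.

LEMMA 7.1. *With $u=9/10$,*
$$\int\exp\Bigl(\sum_j\frac{u^j\tau_j^2}{2j}\Bigr)d\nu\le C,\qquad\int\Bigl(\frac{d\mu_p}{d\nu}\Bigr)^{3/2}d\nu\le C .$$
*The series $\Psi$ converges in $L^1(\nu)$ uniformly in $k$ and $p$.*

*Proof.* The functions $\exp\sum u^j(\tau_j^2\pm\tau_{2j})/(2j)$ are the graded characters of the symmetric algebras of $\mathrm{Sym}^2\mathbb C^{2k}$ and $\bigwedge^2\mathbb C^{2k}$. In degree $d$ these are sums of irreducible $GL_{2k}$-modules, at most one for each partition of $d$. Each such module has at most one line of invariants under $SO_{2k}$ or $Sp_{2k}$. So both integrals are at most $\prod_j(1-u^j)^{-1}$. The Cauchy–Schwarz inequality gives the first bound.

In particular $\int\tau_j^2d\nu\le Cju^{-j}$. Since $t\le1/2$ and $|b_j|\le t^j$, the series $\Psi$ converges uniformly in $L^1(\nu)$. Jensen's inequality gives $\int e^\Psi d\nu\ge1/C$. Finally, $\frac32t^j\le\frac56u^j$, and completing squares gives $\frac32\Psi\le\sum u^j\tau_j^2/(2j)+C$. The second bound follows. ∎

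*Proof of Theorem 1.2.* We may assume $p^{4n}\le Q^c$, since otherwise the bound is trivial. Put $d=\lfloor c\log Q/(4\log p)\rfloor$. Then $n\le d\le\log Q$ and $p^{2d}\ge Q^{c/4}$.

Let $E_a$ and $H_b$ be the elementary and complete symmetric functions of the $2k$ numbers $x_i^{\pm1}$. In the following sums $0\le a\le2k$ and $0\le b\le d$. We have
$$\Bigl(\sum_a(-1)^aE_ay^a\Bigr)\Bigl(\sum_bH_by^b\Bigr)=1+\sum_{a+b>d}(-1)^aE_aH_by^{a+b}.$$
The left side vanishes when $1/y$ is a Satake parameter of largest absolute value. By Cauchy–Schwarz, since $E_a(f)$ and $H_b(f)$ are real,
$$p^{2d\sigma_p(f)}\le F(f),\qquad F=(d+1)^2\sum_{a,b}E_a^2H_b^2 .$$
The height of $F$ is at most $p^{4d}\le Q^c$.

By the first fundamental theorem of invariant theory [24], the $O_{2k}$- or $Sp_{2k}$-invariants in the 24th tensor power of $\bigwedge^a$ or $\mathrm{Sym}^b$ are spanned by complete contractions. Up to sign, a contraction is determined by the number of links between each pair of factors. Hence $\int E_a^{24}d\nu$ and $\int H_b^{24}d\nu$ are at most $2(d+1)^{300}$; the factor $2$ accounts for the passage from $O$ to $SO$.

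Hölder's inequality and Lemma 7.1 give $\|E_a^2H_b^2\|\le Cd^{50}$, so $\|F\|\le Cd^{54}$. By Theorem 1.1 the mean of $F(f)$ is at most $2\|F\|\le(\log Q)^{60}$. Markov's inequality finishes the proof. ∎

*Proof of Theorem 1.3.* By (1.3) the operator $T_p/\sqrt{\deg T_p}$ corresponds to $\tau_1/\|\tau_1\|$. Passing to a subsequence, assume that $\epsilon$ is constant and $t\to t_0$.

By the theorem of P. Diaconis and M. Shahshahani [7], the $\tau_j$ tend under $\nu$ to independent normal variables, with $\tau_1$ standard. By Lemma 7.1 the series $\Psi$ may be truncated with a uniformly small error in $L^1(\nu)$, and each function $\tau_1^ve^\Psi$ is uniformly integrable. The only term of $\Psi$ involving $\tau_1$ is $t\tau_1^2/2$. So the moments of $\tau_1$ under $\mu_p$ tend to those of the centred normal law of variance $(1-t_0)^{-1}$.

A fixed monomial in the variables $\tau_1/\|\tau_1\|$ at $p_1,\dots,p_m$ has bounded norm and height $Q^{o(1)}$. By Theorem 1.1 its mean over the eigenforms tends to the corresponding Gaussian moment. These moments determine the normal law. ∎

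*Proof of the Proposition and the Corollary.* Take $\kappa=c/24$. Part i) follows from Theorem 1.1, as $Q\ge N^{1/(3n)}$, and part iii) follows from Theorem 1.3. Since $Q\ge n^n$ and $N\le Q^{3n}$, the condition $N\to\infty$ forces $Q\to\infty$ and $n=o(\log Q)$. For $N\ge N_0(p,\sigma_0)$ the bound of Theorem 1.2 is thus at most $NQ^{-c\sigma/8}$. This gives ii).

The theta-series of degree $g$ of the $L_i$ span the same space as the series
$$\Theta^{(g)}(f)=\sum_i\frac{f(L_i)}{|O(L_i)|}\,\Theta^{(g)}(L_i),$$
where $f$ runs over the eigenforms of trivial weight. We use the generalized Eichler commutation relation (S. Rallis [15]; see S. Kudla [11] for either parity of $n$). It states in particular that if $g<n/2-1$ and $\Theta^{(g)}(f)\ne0$, then $f$ has a Satake parameter of absolute value $p^{n/2-1-g}$ at every odd good prime $p$. Apply ii) with $\sigma=n/2-1-g\ge1/2$. ∎

## 8. Concluding remarks

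The exponents have the right order in $n$. For trivial $\rho$ the constant function has parameters $p^{n/2-1},p^{n/2-2},\dots$. So the mean of $\tau_j^2$ over the eigenforms is at least $p^{j(n-2)}/h$, while its Plancherel integral and its norm are at most $n^2$. The conclusion of Theorem 1.1 therefore fails for $\tau_j^2$ once its height $p^{2j}$ exceeds $(2n^2h)^{2/(n-2)}$. The same eigenform shows that $\kappa/n$ in ii) cannot be replaced by anything larger than $2/(n-2)$.

For odd $n$ the eigenvalues accessible through Shimura's lift of theta-series are those of the eigenforms with $\Theta^{(1)}(f)\neq0$. Under the assumptions of the Corollary there are at most $h^{1-\kappa/3}$ of these. So in many variables no correspondence of Shimura's type can describe the whole Eichler matrix, as the Clifford lift does for ternary forms. For the degree at which the theta-series of even unimodular lattices become linearly independent, see [6] and M. Müller [14].

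Several questions remain open here. We have not reached the Sarnak–Xue value of the constant. The main loss is in §4, which uses only a small part of the conditions that an automorph imposes on a lattice. The ranks below $n_0$ and the Hecke operators at singular primes are not covered. Nor do we express the Shimura lift of an individual theta-series through other theta-series, which was the form in which [1] posed its question.
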